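\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Finsler metrics of positive flag curvature on compact Lie groups and symmetric spaces of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The generalized Hopf conjecture predicts that a compact symmetric space of rank at least two carries no metric of positive curvature. In this paper, we study its Finsler version for irreducible spaces. The main result is that every irreducible simply connected compact symmetric space of rank two, with the possible exception of $\mathrm{SU}(3)/\mathrm{SO}(3)$ and $\mathrm{G}_2/\mathrm{SO}(4)$, admits a smooth Finsler metric of positive flag curvature. This applies to the Lie groups $\mathrm{SU}(3)$, $\mathrm{Sp}(2)$ and $\mathrm{G}_2$ and to three infinite families of Grassmannians. The metrics are obtained by translating the indicatrix by a Killing vector field, and then deforming the result by the Hilbert transform of a vector field along the new geodesics.
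\end{abstract}

\section{Introduction}

A Finsler space is called positively curved if all its flag curvatures are positive. For a Riemannian metric this means positive sectional curvature. A compact symmetric space is non-negatively curved, and it is positively curved only when its rank is one. The generalized Hopf conjecture asserts that there is no positively curved metric at all on a product of two closed manifolds, or on a symmetric space of rank at least two; see \cite{Zi07}.

Recently there has been great progress on the first half of this conjecture. Brendle and Hung \cite{BH26} constructed a Riemannian metric of positive curvature on $S^2\times S^2$. Such metrics have since been announced on $S^2\times S^3$ and $S^3\times S^3$ \cite{GFL1,GFL2} and on $S^7\times S^7$ \cite{LP26}. The symmetric spaces in these works are all reducible. As far as we know, no irreducible symmetric space of higher rank, and in particular no simple Lie group of higher rank, was known to carry a positively curved metric, either Riemannian or Finslerian.

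In Finsler geometry the problem has been approached from two sides. Invariant metrics were studied in \cite{XDHH17}; the rank inequality proved there excludes left invariant positively curved metrics on compact Lie groups of rank two. On the other hand, Xu and Deng \cite{XD16} introduced the weaker requirement that each tangent plane contains at least one flag pole with positive curvature. Using Killing navigation, Xu \cite{Xu16} found metrics with this property on all compact simply connected coset spaces. In this paper we obtain positivity for all flags. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be an irreducible simply connected compact symmetric space of rank two, different from $\mathrm{SU}(3)/\mathrm{SO}(3)$ and $\mathrm{G}_2/\mathrm{SO}(4)$. Then $M$ admits a smooth Finsler metric of positive flag curvature. The metric can be chosen arbitrarily $C^0$-close to the symmetric metric.
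\end{theorem}

The spaces in the theorem are the Lie groups $\mathrm{SU}(3)$, $\mathrm{Sp}(2)$, $\mathrm{G}_2$; the Grassmannians of oriented $2$-planes in $\R^n$ $(n\geq5)$ and of $2$-planes in $\mathbb{C}^n$ and $\mathbb{H}^n$ $(n\geq 4)$; and
$$\mathrm{SU}(6)/\mathrm{Sp}(3),\quad \mathrm{SO}(10)/\mathrm{U}(5),\quad \mathrm{E}_6/\mathrm{F}_4,\quad \mathrm{E}_6/\mathrm{Spin}(10)\mathrm{U}(1).$$
Thus the second half of the generalized Hopf conjecture fails in Finsler geometry, in infinitely many dimensions. We do not claim that the metrics are reversible. We also do not settle the two excluded spaces, or the spaces of rank at least three.

Our starting point is the idea of Deng and Xu \cite{DX12} on Clifford-Wolf translations. They translate the indicatrix of a bi-invariant metric by a Killing vector field. The geodesics become the curves $\exp(tX)g\exp(-tV)$, so that the new metric can be studied through the old one, and the exceptional vectors are removed by counting codimensions. Such translations go back to Katok \cite{Ka73} (see also \cite{Zi83}), and they do not create any curvature \cite{HM07,FM18}. They do, however, change the frequencies with which a given vector field oscillates along a geodesic. We show that a flat direction can be made positively curved, to second order, by a vector field which has a frequency lower than that of the Jacobi fields. After a generic translation, one vector field does this for all flat directions at once.

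Two other ideas are borrowed. The description of curvature by curves of Lagrangian subspaces comes from \cite{AG97,AD09}. Our deformation was suggested by the theorem of Lempert and Sz\H{o}ke \cite{LS91} that an entire Grauert tube forces non-negative curvature, and by the holomorphic constructions in \cite{Br02,LM02}. No result of these five papers is needed in the proofs.

The paper is arranged as follows. In Section 2, we recall some facts on flag curvature and symmetric spaces. In Section 3, we compute the curvature of a symplectic deformation of a Killing navigation metric. In Section 4, we state a theorem on the existence of a suitable vector field (Theorem \ref{prep}) and deduce Theorem \ref{main} from it. In Section 5, we prove Theorem \ref{prep} case by case.

\section{Preliminary}

We refer to \cite{BCS00} for Finsler geometry and to \cite{He78} for symmetric spaces.

\begin{definition}
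A Finsler metric on $M$ is a function $F$ on $TM$, smooth and positive on $TM\backslash0$ and positively homogeneous of degree one, such that the fibre Hessian $g_y$ of $\frac12F^2$ is positive definite for all $y\neq0$.
\end{definition}

Along a unit speed geodesic with velocity $y$, there is a covariant derivative $D$ preserving $g_y$, and the Jacobi equation is $D^2J+R_yJ=0$. The metric is positively curved if $g_y(R_yY,Y)>0$ for all nonzero $Y$ which are $g_y$-orthogonal to $y$.

We will work with the dual norm $H$ on $T^*M$. A smooth positive function $H$ on $T^*M\backslash0$, homogeneous of degree one, is the dual norm of a Finsler metric if and only if its fibre Hessian $\mathrm{Hess}\,H$ is positive definite modulo the radial direction. The trajectories of its Hamiltonian field $\vec H$ then project to the unit speed geodesics. We use the conventions $\omega=dp\wedge dx$, $\vec H=(\partial_pH,-\partial_xH)$ and $\{u,u'\}=\vec u\,u'$.

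Let $e(t)$ be a vector field along a trajectory of $\vec H$. We transport it to one tangent space by the linearized flow, denote the derivatives of the resulting curve by primes, and put
\begin{equation}\label{defQ}
Q(e)=\omega(e'',e')+\tfrac12\,\omega(e',e)''.
\end{equation}
If $e$ is vertical, then $\omega(e',e)=\mathrm{Hess}\,H(e,e)$.

\begin{lemma}\label{Qlemma}
Let $H$ be the dual norm of a Finsler metric, let $e$ be a vertical field along a trajectory in $\{H=1\}$, and let $Y=\mathrm{Hess}\,H\cdot e$. Then
$$Q(e)=g_y(R_yY,Y)+3g_y(DY,DY).$$
\end{lemma}

\begin{proof}
The field $Y$ is orthogonal to the geodesic, and $|Y|^2=\omega(e',e)$. We have $\omega(e(t),e(s))=g_y(Y(t),J_s(t))$, where $J_s$ is the Jacobi field with $J_s(s)=0$ and $DJ_s(s)=Y(s)$. In a parallel frame,
$$J_s(t)=(t-s)Y(s)-\tfrac16(t-s)^3R_yY(s)+O(|t-s|^4).$$
Hence
$$t|Y(t)|^2+t|Y(-t)|^2-\omega(e(t),e(-t))=\tfrac43t^3\big(g_y(R_yY,Y)+3|DY|^2\big)+O(t^4).$$
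Expanding the left side directly, we find that its $t^3$-coefficient is $\frac23\omega(e''',e)+2\omega(e'',e')=\frac43Q(e)$.
\end{proof}

\medskip
From now on $M=G/K$ is an irreducible simply connected compact symmetric space of rank two, with $G$ compact, connected and semisimple. Let $\fg=\fk+\fp$ be the Cartan decomposition, orthogonal for an invariant inner product $\la\,,\ra$. Fix a maximal abelian subspace $\fa\subset\fp$. Let $W$ be the Weyl group, $\Delta^+$ a set of positive restricted roots, $\theta$ the highest root, and $\fa_+$ the closed Weyl chamber. We need the following facts.

\begin{description}
\item{(S1)} We have $\fp=\fa+\sum_{\alpha\in\Delta^+}\fp_\alpha$, with $\dim\fp_\alpha=m_\alpha$. For $y\in\fp_\alpha$ there is $k_y\in\fk$ with $[h,y]=\alpha(h)k_y$ and $[h,k_y]=-\alpha(h)y$ for all $h\in\fa$. We write $\fp_0=\fa$ and $\fp_{-\alpha}=\fp_\alpha$. For $y\in\fp_\alpha$ and $y'\in\fp_\beta$ we have $[k_{y'},y]\in\fp_{\alpha+\beta}+\fp_{\alpha-\beta}$.
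\item{(S2)} The flats $x\exp(\fa)K$, $x\in G$, are embedded tori isometric to $\fa/\Lambda$, where $\Lambda=\{h\in\fa\mid\exp h\in K\}$. Since $M$ is simply connected, $\Lambda$ is generated by the vectors $2\pi\alpha^\sharp/|\alpha|^2$, $\alpha\in\Delta^+$ \cite[Chapter VII]{He78}. In particular $\alpha(\Lambda)\subset\pi\Z$. The alcove $\{h\in\fa_+\mid\theta(h)\leq\pi\}$ meets each orbit of the affine Weyl group only once. Hence $\theta(h)\geq2\pi$ for all nonzero $h\in\Lambda\cap\fa_+$.
\item{(S3)} A smooth $W$-invariant function on $\fa$ extends to a smooth $\Ad(K)$-invariant function on $\fp$ \cite{Da82}.
\item{(S4)} If $m_\theta=1$, then either the root system is of type $B_2$ or $BC_2$, or $M$ is one of the two spaces excluded in Theorem \ref{main} \cite[Chapter X]{He78}.
\end{description}

We fix a maximal torus $T\subset G$ with Lie algebra $\ft$. It has only finitely many fixed points on any homogeneous space of $G$. For $Z\in\fg$ and a function $u$ on $G$, we write $d_Zu(x)=\frac{d}{ds}u(x\exp sZ)|_{s=0}$.

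\section{Killing navigation and symplectic deformations}

We identify $T^*M$ with $G\times_K\fp$. Every point can be written as $[x,p]$ with $p\in\fa_+$. The choice of $x$ identifies the tangent space at $[x,p]$ with $\fp\oplus\fp$, where $(a,b)$ is the velocity of $[x\exp(sa),p+sb]$. Then
$$\omega((a,b),(a',b'))=\la b,a'\ra-\la b',a\ra.$$

Let $\Phi$ be a smooth $\Ad(K)$-invariant function on an invariant open subset of $\fp$, and let $V\in\ft$. Consider
\begin{equation}\label{nav}
H[x,p]=\Phi(p)+\la V,\Ad(x)p\ra .
\end{equation}
When $\Phi$ is a dual norm, the second term translates each indicatrix by the Killing vector field $V$.

\begin{lemma}\label{flow}
Put $v=\nabla\Phi(p)$. The trajectory of (\ref{nav}) through $[x,p]$ is $[x(t),p]$, where $x(t)=\exp(tV)\,x\exp(tv)$. In the frames $x(t)$, the linearized flow is
$$a'=Bb,\qquad b'=-Ca,\qquad\mbox{where }B=\mathrm{Hess}\,\Phi(p),\quad C=-\ad(p)\,\ad(v).$$
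If $p\in\fa$, then $v\in\fa$, $B$ preserves $\fa$, and $C$ vanishes on $\fa$. On $\fp_\alpha$ these operators are scalars $B_\alpha$ and $C_\alpha$, with
$$\lambda_\alpha:=\alpha(v)=B_\alpha\,\alpha(p),\qquad C_\alpha=\lambda_\alpha\,\alpha(p).$$
\end{lemma}

\begin{proof}
The two terms of $H$ Poisson commute. The second generates the left translations by $\exp(tV)$, which preserve the frames. The first is parallel, so it generates $[x,p]\mapsto[x\exp(tv),p]$.

Write a variation of the latter flow as $[x(t)\exp(s(a+k)),p+sb_0]$, with $a(t)\in\fp$, $k(t)\in\fk$ and $b_0$ constant. Then $a'=Bb_0+[k,v]$, $k'=-[v,a]$ and $b=b_0+[k,p]$. The invariance of $\Phi$ gives $B[k,p]=[k,v]$, and the two equations follow. The same identity and (S1) give the last assertions for regular $p$, and hence for all $p\in\fa$ by continuity.
\end{proof}

\medskip
Now suppose that $H$ is positive and homogeneous of degree one. Let $\Psi_\ep$ be a smooth family of homogeneous symplectic diffeomorphisms of $T^*M\backslash0$, with $\Psi_0=\mathrm{id}$. For small $\ep$, the image of the vertical distribution under $\Psi_\ep$ is a graph $\{a=Sb\}$. Here $S$ is symmetric, $Sp=0$, and
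$$S=\ep S_1+\ep^2S_2+O(\ep^3).$$
The vertical fields along trajectories of $H\circ\Psi_\ep$ correspond to the fields $e=(S\xi,\xi)$ along trajectories of $H$, and this correspondence preserves (\ref{defQ}). Below, a prime on a matrix or on an element of $\fp$ denotes the derivative in the frames $x(t)$.

\begin{lemma}\label{expansion}
Put $\zeta=\xi'+CS\xi$ and $\Omega=BC=CB$. Then $Q(e)$ is a quadratic form
$$Q=Q_0+\ep Q_1+\ep^2Q_2+O(\ep^3)$$
in $(\xi,\zeta)\in\fp\oplus\fp$, where
\begin{align}
Q_0&=\la B\xi,\Omega\xi\ra+3\la B\zeta,\zeta\ra,\label{Q0}\\
Q_1&=-\tfrac12\la S_1'''\xi,\xi\ra-3\la S_1'\Omega\xi,\xi\ra-3\la(S_1''+S_1\Omega+\Omega S_1)\xi,\zeta\ra-3\la S_1'\zeta,\zeta\ra.\label{Q1}
\end{align}
If $p,w\in\fa$, $a=S_1w$ and $\varrho=\la S_2w,w\ra$, then
\begin{equation}\label{Q2}
Q_2(w,0)=3\la Ca',a'\ra+3\la Ca,a''\ra+\la Ca,\Omega a\ra-\tfrac12\varrho'''.
\end{equation}
Suppose that $Q(\xi,\zeta)>0$ whenever $|p|=1$ and $\xi,\zeta\perp p$ are not both zero. Then $H\circ\Psi_\ep$ is the dual norm of a positively curved Finsler metric.
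\end{lemma}

\begin{proof}
In the symplectic coordinates $(\tilde a,b)=(a-Sb,b)$, the linearized flow is
$$\tilde a'=\tilde Bb+SC\tilde a,\qquad b'=-C\tilde a-CSb,\qquad \tilde B=B-S'+SCS.$$
In these coordinates $e=(0,\xi)$, $e'=(-\tilde B\xi,\zeta)$, and
$$e''=\big(-(\tilde B\xi)'+SC\tilde B\xi-\tilde B\zeta,\ \zeta'-C\tilde B\xi+CS\zeta\big).$$
Thus $\omega(e',e)=\la\tilde B\xi,\xi\ra$. Put $2\Theta=-\tilde B'+SC\tilde B+\tilde BCS$. Then $\frac12\omega(e',e)'=\la\tilde B\xi,\zeta\ra-\la\Theta\xi,\xi\ra$. When we substitute into (\ref{defQ}), the terms with $\zeta'$ cancel, and we get
\begin{equation}\label{exactQ}
Q=\la\tilde B\xi,C\tilde B\xi\ra-\la\Theta'\xi,\xi\ra+2\la\Theta\xi,CS\xi\ra-6\la\Theta\xi,\zeta\ra+3\la\tilde B\zeta,\zeta\ra.
\end{equation}
The $\ep$-coefficient of $\Theta$ is $\frac12(S_1''+S_1\Omega+\Omega S_1)$, which gives (\ref{Q0}) and (\ref{Q1}). Since $Cw=\Omega w=0$, the $\ep^2$-coefficient of $\la\Theta w,w\ra$ is $\frac12\varrho''-2\la Ca,a'\ra$, which gives (\ref{Q2}).

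The radial field $(0,p)$ is invariant under the flow and lies in the Lagrangian distribution $\{a=Sb\}$. So adding a multiple $r(t)(0,p)$ to $e$ does not change $\omega(e(s),e(t))$, or $Q(e)$. It changes $(\xi,\zeta)$ by $(rp,r'p)$. Under our assumption, the case $\xi=0$ of (\ref{exactQ}) shows that $H\circ\Psi_\ep$ is a dual norm. Moreover $Q(e)>0$ whenever $e$ is not radial. Apply Lemma \ref{Qlemma} to parallel fields $Y$.
\end{proof}

\section{Positively curved metrics on symmetric spaces of rank two}

We regard a vector field on $M$ as a $K$-equivariant map $X:G\to\fp$. It is called $G$-finite if its translates span a finite dimensional space. For $\alpha\in\Delta^+$, let $\alpha^\perp\in\fa$ be defined by
$$\alpha(p)w-\alpha(w)p=\det(p,w)\,\alpha^\perp,\qquad p,w\in\fa,$$
where an orientation of $\fa$ is fixed. For $y\in\fp_\alpha$, put
$$c_{\alpha,y}(x)=\la d_yX(x),\alpha^\perp\ra .$$
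This is an entry of the covariant derivative of $X$ at $xK$.

\begin{definition}
Let $X$ be a $G$-finite vector field and $V\in\ft$. The pair $(X,V)$ is called admissible if, for every $x\in G$ and every unit vector $p\in\fa_+$, there are $\alpha\in\Delta^+$ and $y\in\fp_\alpha$ such that the trigonometric polynomial
$$t\mapsto c_{\alpha,y}(\exp(tV)\,x\exp(tp))$$
has a nonzero coefficient at some frequency in the open interval $(-\alpha(p),\alpha(p))$.
\end{definition}

The proof of Theorem \ref{main} rests on the following theorem, whose proof is postponed to Section 5.

\begin{theorem}\label{prep}
Let $M$ be as in Theorem \ref{main}. Then there is a $G$-finite vector field $X$ such that $(X,V)$ is admissible for every sufficiently small $V\in\ft$ which generates a dense subgroup of $T$.
\end{theorem}

We fix such a field $X$. Let $\mathcal E$ be a finite dimensional bi-invariant space of functions on $G$, closed under complex conjugation, which contains the components of $X$ and all products of two elements of the bi-invariant space generated by them. We say that a function $u$ on $G$ has type $(\kappa,\mu)\in\ft^*\times\fa^*$ if
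$$u(\exp Z\cdot x\exp h)=e^{i\kappa(Z)+i\mu(h)}u(x),\qquad Z\in\ft,\ h\in\fa .$$
Each $u\in\mathcal E$ is a sum of components $u^{\kappa\mu}$ of pure type. The set $\Pi$ of the types occurring in $\mathcal E$ is finite, and it is invariant under the action of $W$ on $\mu$.

Fix $V$ as in Theorem \ref{prep}, so small that $|V|<\frac12$ and $|\kappa(V)|<\frac12|\mu|$ for all $(\kappa,\mu)\in\Pi$ with $\mu\neq0$. Along the curve $\exp(tV)x\exp(tv)$, a function of type $(\kappa,\mu)$ oscillates with the frequency
$$\nu_{\kappa\mu}(v)=\kappa(V)+\mu(v).$$
We write $\hat p=p/|p|$.

\subsection{The construction of the metric}

The gain of curvature will be measured by the kernel
\begin{align*}
N(r,s)={}&1-\tfrac32(r-s)^2+\tfrac12|r-s|^3\\
&-\tfrac34(1-r^2)(1-s^2)-\tfrac14rs(3-r^2)(3-s^2)
\end{align*}
on $[-1,1]^2$, which we extend by zero to $\R^2$.

\begin{lemma}\label{beam}
The function $N$ is continuous. If $r_1,\dots,r_k$ are distinct real numbers and $z_j\in\mathbb C$, then $\sum N(r_j,r_l)z_j\bar z_l\geq0$. Equality holds only if $z_j=0$ whenever $|r_j|<1$.
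\end{lemma}

\begin{proof}
Direct substitution shows that $N$ and $\partial_rN$ vanish at $r=\pm1$. Moreover $\partial_r^4N=6\delta_s$ on $(-1,1)$. Put $u=\sum z_jN(\cdot,r_j)$. Integration by parts gives $\int_{-1}^1|u''|^2=6\sum N(r_j,r_l)z_j\bar z_l$. If this vanishes, then $u''''=6\sum z_j\delta_{r_j}$ vanishes on $(-1,1)$.
\end{proof}

\medskip
For $x\in G$ and $v\in\fa_+$, define
$$\mathcal G(x,v)=\sum_{\alpha,y}\alpha(v)^3\sum_{(\kappa,\mu),(\kappa',\mu')}N\Big(\frac{\nu_{\kappa\mu}(v)}{\alpha(v)},\frac{\nu_{\kappa'\mu'}(v)}{\alpha(v)}\Big)\,c^{\kappa\mu}_{\alpha,y}(x)\,\overline{c^{\kappa'\mu'}_{\alpha,y}(x)}.$$
Here $y$ runs through an orthonormal basis of $\fp_\alpha$, and the terms with $\alpha(v)=0$ are zero. This function is continuous. By admissibility and Lemma \ref{beam}, it is positive when $|v|=1$. Hence there are $\delta_0,c_0>0$ such that
\begin{equation}\label{gain}
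\mathcal G(x,v)\geq c_0\quad\mbox{for all }x\in G\mbox{ and all }v\in\fa_+\mbox{ with }\big||v|-1\big|\leq\delta_0.
\end{equation}

We will separate the positive frequencies from the negative ones by a smooth cut-off. To make this separation exact, we first modify the norm $|p|$, so that a frequency which passes through zero stays at zero for a while.

\begin{lemma}\label{Phi0}
There are $\sigma>0$ and a smooth, convex, positive, $\Ad(K)$-invariant function $\Phi_0$ on $\fp\backslash0$, homogeneous of degree one, with the following properties. For $p\in\fa\backslash0$, the gradient $v_0=\nabla\Phi_0(p)$ satisfies $|v_0-\hat p|\leq\delta_0$, and for all $(\kappa,\mu)\in\Pi$,
\begin{equation}\label{sign}
\pm\nu_{\kappa\mu}(v_0)>0\quad\Longrightarrow\quad\pm\nu_{\kappa\mu}(\hat p)\geq\sigma .
\end{equation}
The function $\Phi_0$ can be chosen arbitrarily $C^0$-close to $|p|$ on the unit sphere.
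\end{lemma}

\begin{proof}
The lines $\{\nu_{\kappa\mu}=0\}$, $\mu\neq0$, cross the unit circle of $\fa$ transversally, in a finite $W$-invariant set $\{q_j\}$. For small $\delta>0$, choose a smooth convex function $m$ with $m(s)=0$ for $s\leq-\delta/2$ and $m(s)=s$ for $s\geq\delta/2$. On $\fa\backslash0$ put
$$\Phi_0(p)=(1-\delta)|p|+\sum_j|p|\,m(s_j),\qquad s_j=\la q_j,\hat p\ra-1+\delta.$$
The $j$-th term is supported over a small arc about $q_j$, and these arcs are disjoint. We have $m(s)-sm'(s)=\int_s^\infty rm''(r)dr$, which lies between $0$ and $\frac\delta2(1-m'(s))$. So over the $j$-th arc,
$$v_0=m'(s_j)\,q_j+(1-m'(s_j))(1-\delta')\,\hat p,\qquad\delta/2\leq\delta'\leq\delta,$$
while $v_0=(1-\delta)\hat p$ elsewhere. For orthonormal $p,w\in\fa$ over this arc,
$$\mathrm{Hess}\,\Phi_0(w,w)=m''(s_j)\la q_j,w\ra^2+(1-m'(s_j))(1-\delta')\geq0.$$
Thus $\Phi_0$ is convex on $\fa$, and $v_0$ is close to $\hat p$. Extend $\Phi_0$ to $\fp\backslash 0$ by (S3). Convexity and $W$-invariance give $\alpha(v_0)\alpha(p)\geq0$. So $B_\alpha\geq0$ in Lemma \ref{flow}, and the extension is convex.

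It remains to check (\ref{sign}) for $\nu=\nu_{\kappa\mu}$. This is clear if $\mu=0$, or if $\hat p$ lies in the $j$-th arc and $\nu(q_j)\neq0$. If $\hat p$ lies in the $j$-th arc and $\nu(q_j)=0$, then
$$\nu(v_0)=(1-m'(s_j))\big(\nu(\hat p)+O(\delta)\big).$$
If this is nonzero, then $s_j<\delta/2$, so $|\hat p-q_j|\geq\sqrt\delta$. By transversality $|\nu(\hat p)|$ is at least a fixed multiple of $\sqrt\delta$, which dominates the term $O(\delta)$. The same argument applies outside the arcs.
\end{proof}

\medskip
Choose a smooth function $\chi$ on $\R$ with $\chi(s)+\chi(-s)=1$ and $\chi(s)=1$ for $s\geq\sigma$. For $p\in\fp\backslash0$, the operator
$$\mathcal D_pu(x)=\frac{d}{dt}u(\exp(tV)x\exp(t\hat p))\Big|_{t=0}$$
is skew-Hermitian on $\mathcal E$, and it depends smoothly and $K$-equivariantly on $p$. Let $u$ be a smooth function on $T^*M\backslash0$ with $u(\cdot,p)\in\mathcal E$ for all $p$. Then
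$$u_+(\cdot,p)=\chi(-i\mathcal D_p)u(\cdot,p),\qquad u_-=u-u_+$$
are smooth functions on $T^*M\backslash0$, and $\overline{u_+}=(\bar u)_-$. For $p\in\fa$ we have $u_+^{\kappa\mu}=\chi(\nu_{\kappa\mu}(\hat p))u^{\kappa\mu}$. So (\ref{sign}) gives
\begin{equation}\label{split}
u_+^{\kappa\mu}=u^{\kappa\mu}\ \mbox{ where }\nu_{\kappa\mu}(v_0)>0,\qquad u_+^{\kappa\mu}=0\ \mbox{ where }\nu_{\kappa\mu}(v_0)<0 .
\end{equation}

We apply this to $f=\la X,p\ra$ and to the purely imaginary function $\phi=\{f_+,f_-\}$. The functions
$$\psi_1=i(f_--f_+),\qquad\psi_2=\phi_+-\phi_-$$
are real, smooth and homogeneous of degree one. The first is a smoothed Hilbert transform of $f$ along the geodesics of the Randers metric dual to $|p|+\la V,\Ad(x)p\ra$. Let $\Psi_\ep$ be the time-one map of the Hamiltonian $\ep\psi_1+\ep^2\psi_2$. Then $S_1=\mathrm{Hess}\,\psi_1$. Finally, put
\begin{equation}\label{Heta}
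H_\eta=\Phi_0(p)+\eta|p|+\la V,\Ad(x)p\ra .
\end{equation}
We will show that, for $\eta=\sqrt\ep$ and small $\ep>0$, the function $H_\eta\circ\Psi_\ep$ is the dual norm of a positively curved metric. Notice that the forms $Q_j$ of Lemma \ref{expansion} depend smoothly on $(x,p,\eta)$, including at $\eta=0$.

\subsection{Two estimates}

We first record how $S_1$ is computed on the regular set. Let $p\in\fa$ be regular, $w\in\fa$, $y\in\fp_\alpha$ and $y'\in\fp_\beta$. For a function $u$ on $T^*M\backslash0$, we write $\partial_b u$ for its fibre derivative in the direction $b\in\fp$. Then $d_ku=\partial_{[k,p]}u$ for $k\in\fk$. Hence
\begin{align}
\mathrm{Hess}\,u(w,y)&=\partial_w\big(d_{k_y}u/\alpha(p)\big),\label{hess1}\\
\alpha(p)\beta(p)\,\mathrm{Hess}\,u(y,y')&=d_{k_{y'}}d_{k_y}u-\alpha(p)\,\partial_{[k_{y'},y]}u.\label{hess2}
\end{align}
By (S1), the operator $d_{k_y\pm iy}$ changes the type $(\kappa,\mu)$ into $(\kappa,\mu\pm\alpha)$.

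\begin{lemma}\label{first}
Let $p\in\fa_+$ be a unit vector, $0\leq\eta\leq1$, and $\alpha,\beta\in\Delta^+\cup\{0\}$. Put $\lambda_0=0$. Along the trajectory of $H_\eta$, the $k$-th derivative of the block $\fp_\alpha\times\fp_\beta$ of $S_1$ is $O((\lambda_\alpha+\lambda_\beta+\eta)^k)$ for $k\leq3$, uniformly in $x$, $p$ and $\eta$.
\end{lemma}

\begin{proof}
By continuity we may assume that $p$ is regular. By (\ref{hess1}), (\ref{hess2}) and (S1), the $(\kappa,\mu)$-component of this block depends only on the components of $\psi_1$ of types $(\kappa,\mu\pm\alpha\pm\beta)$.

Put $v=v_0+\eta p$, and suppose that $|\nu_{\kappa\mu}(v)|>\lambda_\alpha+\lambda_\beta+c\eta$, where $c$ is a large constant depending only on $\Pi$ and $\Delta^+$. Then the numbers $\nu_{\kappa,\mu\pm\alpha\pm\beta}(v_0)$ are nonzero and have the same sign. By (\ref{split}), near $p$ all these components of $\psi_1$ agree with those of $-if$, or all agree with those of $if$. But $\mathrm{Hess}\,f=0$, so the $(\kappa,\mu)$-component of the block vanishes.

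The block is therefore a uniformly bounded trigonometric polynomial in $t$, with frequencies at most $\lambda_\alpha+\lambda_\beta+c\eta$ in absolute value. The assertion follows from Bernstein's inequality.
\end{proof}

\medskip
The next lemma contains the main computation. We use the same letter for a quadratic form and for its polarization.

\begin{lemma}\label{second}
Let $\eta=0$. There is $c_1>0$ with the following property. If $|p|=1$, $w\in\fp$, $w\perp p$ and $[p,w]=0$, then for all $x\in G$ and $\xi,\zeta\in\fp$,
\begin{equation}\label{secondeq}
Q_0(\xi,\zeta)+2Q_1\big((w,0),(\xi,\zeta)\big)+Q_2(w,0)\geq c_1|w|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Conjugating by $K$, we may assume that $p\in\fa_+$ and $w\in\fa$. We will prove the lower bound $c_1\det(p,w)^2$ for all $w\in\fa$. By continuity we may then assume that $p$ is regular. Along the trajectory, put $a=S_1w$ and $\varrho=\la S_2w,w\ra$. Let $a_0$ and $a_\alpha$ be the components of $a$ in $\fa$ and $\fp_\alpha$, and put $\beta_\alpha=\sqrt{\alpha(p)}\,a_\alpha$. All of these are real trigonometric polynomials in $t$.

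\smallskip
\emph{Step 1. A factorization.} Put $u_1=-2if_+$ and $u_2=2\phi_+$. Then $\psi_1=u_1+if$ and $\psi_2=u_2-\frac12\{u_1,if\}$. By the Campbell-Hausdorff formula, on complex vector fields we have
$$\Psi_{\ep*}=\exp(-\ep\,\ad\,\vec u_1-\ep^2\ad\,\vec u_2)\circ\exp(-i\ep\,\ad\,\vec f\,)+O(\ep^3),$$
where the exponentials are truncated at order two. Since $f$ is linear in $p$, the last factor preserves vertical fields. Let $E$ be the vertical field $(0,w)$, defined on the regular set by means of representatives $[x,p]$ with $p\in\fa_+$. It follows that
\begin{align*}
e&=E-\ep[\vec u_1,E]+\ep^2\big(\tfrac12[\vec u_1,[\vec u_1,E]]-[\vec u_2,E]\big)\\
&=(\ep a_1+\ep^2a_2,\ w+\ep b_1+\ep^2b_2)
\end{align*}
lies in the complexified graph of $S$, up to $O(\ep^3)$. Extending $\la\,,\ra$ complex bilinearly, we get
\begin{equation}\label{graph}
a_1=a,\qquad\la a_2,w\ra=\varrho+\la a,b_1\ra .
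\end{equation}

\smallskip
\emph{Step 2. Frequencies.} The group $T\times\exp\fa$ acts on the regular set by $[x,p]\mapsto[\tau x\exp h,p]$. By Lemma \ref{flow}, applied to $\Phi(p)=\la h,p\ra$, this action is symplectic. It preserves $E$. So we can speak of types of vector fields as well as of functions.

Call a finite sum of functions or vector fields of pure types \emph{forward} if each $(\kappa,\mu)$-component vanishes on the open set where $\nu_{\kappa\mu}(v_0)<0$. By (\ref{split}), $u_1$ and $u_2$ are forward, and so is $E$. Types add under brackets and under $\omega$. If a sum of two frequencies is negative at a point, then one of them is negative near that point. Hence the coefficients of $e$ and of $\omega(E,e)$ are forward. In particular, $\la a_2,w\ra$ has only non-negative frequencies along the trajectory.

The trajectory is the orbit of the subgroup $(\exp tV,\exp tv_0)$. In our frames, the differential of this action is the identity on $\fa\oplus\fa$, and it multiplies $\alpha(p)a_\alpha\pm ib_\alpha$ by $e^{\mp i\lambda_\alpha t}$. Apply this to the forward field $(a,b_1)$. We see that the $\fa$-components of $a$ and $b_1$ have frequencies $\geq0$, and that
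$$\alpha(p)a_\alpha\pm i(b_1)_\alpha\quad\mbox{has frequencies}\quad\geq\mp\lambda_\alpha .$$
Since $a$ is real, it follows that $a_0$ is constant and that the frequencies of $a_\alpha$ lie in $[-\lambda_\alpha,\lambda_\alpha]$. Moreover, $(b_1)_\alpha+i\alpha(p)a_\alpha$ has frequencies $\geq\lambda_\alpha$. So (\ref{graph}) shows that $\varrho-i\sum_\alpha|\beta_\alpha|^2$ has only non-negative frequencies. As $\varrho$ is real, this determines $\varrho$ up to a constant. The result is
\begin{equation}\label{rho}
-\varrho'''=\sum_\alpha\Big|\frac{d}{dt}\Big|^3|\beta_\alpha|^2,
\end{equation}
where $|d/dt|^3$ multiplies $e^{ist}$ by $|s|^3$.

\smallskip
\emph{Step 3. Minimization.} By (\ref{Q1}),
$$2Q_1\big((w,0),(\xi,\zeta)\big)=-\la a'''+3\Omega a',\xi\ra-3\la a''+\Omega a,\zeta\ra .$$
The component $a_0$, and the components $a_\alpha$ with $\lambda_\alpha=0$, are constant. They contribute nothing to this expression, to (\ref{Q2}) or to (\ref{rho}).

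For a root with $\lambda=\lambda_\alpha>0$, write $\beta=\beta_\alpha$, $\xi_\alpha=\sqrt{\alpha(p)}\,\tilde\xi$ and $\zeta_\alpha=\sqrt{\alpha(p)}\,\tilde\zeta$. Its contribution to the left side of (\ref{secondeq}) is
\begin{align*}
&\lambda^3|\tilde\xi|^2+3\lambda|\tilde\zeta|^2-\la\beta'''+3\lambda^2\beta',\tilde\xi\ra-3\la\beta''+\lambda^2\beta,\tilde\zeta\ra\\
&\qquad+3\lambda|\beta'|^2+3\lambda\la\beta,\beta''\ra+\lambda^3|\beta|^2+\tfrac12\Big|\frac{d}{dt}\Big|^3|\beta|^2 .
\end{align*}
The first line is at least
$$-\frac{|\beta'''+3\lambda^2\beta'|^2}{4\lambda^3}-\frac{3|\beta''+\lambda^2\beta|^2}{4\lambda}.$$
Substitute $\beta=\sum_j z_je^{i\lambda r_jt}$, with $|r_j|\leq1$, and compare with the definition of $N$. At $t=0$, the contribution is at least
\begin{equation}\label{contribution}
\lambda^3\sum_{j,l}N(r_j,r_l)\la z_j,\bar z_l\ra .
\end{equation}

\smallskip
\emph{Step 4. The coefficients.} Only the frequencies in the open interval $(-\lambda,\lambda)$ enter (\ref{contribution}). Let $|\nu_{\kappa\mu}(v_0)|<\lambda$ and $y\in\fp_\alpha$. By (\ref{split}), near $p$ we have $\psi_1^{\kappa,\mu\pm\alpha}=\mp if^{\kappa,\mu\pm\alpha}$. Therefore
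$$(d_{k_y}\psi_1)^{\kappa\mu}=\tfrac i2\big(d_{k_y+iy}f^{\kappa,\mu-\alpha}-d_{k_y-iy}f^{\kappa,\mu+\alpha}\big)=-(d_yf)^{\kappa\mu}.$$
Since $d_yf=\la d_yX,p\ra$, formula (\ref{hess1}) gives
$$\la\beta_\alpha,y\ra^{\kappa\mu}=-\det(p,w)\,\alpha(p)^{-3/2}\,c_{\alpha,y}^{\kappa\mu}.$$
Each term (\ref{contribution}) is non-negative by Lemma \ref{beam}, and $\alpha(p)\leq|\theta|$. So the left side of (\ref{secondeq}) is at least $|\theta|^{-3}\det(p,w)^2\,\mathcal G(x,v_0)$. Now apply (\ref{gain}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $\eta=\sqrt\ep$. We claim that, for small $\ep>0$, the form $Q$ associated with $H_\eta$ and $\Psi_\ep$ satisfies the positivity assumption of Lemma \ref{expansion}.

Suppose not. Then there is a sequence $\ep\to0$, with $x\in G$, unit vectors $p\in\fa_+$ and vectors $\xi,\zeta\perp p$, such that
\begin{equation}\label{normalize}
Q(\xi,\zeta)\leq0,\qquad Q_0(\xi,\zeta)+\ep^2|\xi|^2=1 .
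\end{equation}
We omit the index of the sequence. We have $B\geq\eta$ on $p^\perp$. Also $B_\alpha\geq\eta$, $B_\alpha\geq\lambda_\alpha/|\theta|$, and
$$Q_0=\sum_\alpha B_\alpha\lambda_\alpha^2|\xi_\alpha|^2+3\la B\zeta,\zeta\ra,\qquad B_\alpha\lambda_\alpha^2=B_\alpha^3\alpha(p)^2.$$
Therefore the following quantities are bounded:
\begin{equation}\label{bounds}
\ep|\xi|,\qquad\eta^{1/2}|\zeta|,\qquad\lambda_\alpha^{3/2}|\xi_\alpha|,\qquad\lambda_\alpha^{1/2}|\zeta_\alpha|,\qquad\eta^{3/2}\alpha(p)|\xi_\alpha| .
\end{equation}

Passing to a subsequence, we may assume that $(x,p)\to(x_\infty,p_\infty)$. Call a root fast if the limit of $\lambda_\alpha$ is positive. Write $\xi=\xi^f+\xi^s$ and $\zeta=\zeta^f+\zeta^s$, where the first summands lie in the sum of the fast root spaces and the second in its orthogonal complement. By (\ref{bounds}) we may assume that
$$(\xi^f,\zeta^f)\to(\xi_\infty,\zeta_\infty),\qquad\ep(\xi,\zeta)\to(w,0),\qquad w\perp p_\infty.$$
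Since $\ep\eta^{-3/2}\to0$, the last bound in (\ref{bounds}) shows that $w_\alpha=0$ whenever $\alpha(p_\infty)\neq0$. Thus $[p_\infty,w]=0$.

Next we show that $\ep Q_1(\xi^s,\zeta^s)\to0$. Let each of $\alpha,\beta$ be $0$ or a root which is not fast, so that $\lambda_\alpha,\lambda_\beta\to0$. By (\ref{Q1}) and Lemma \ref{first}, it suffices to consider the following terms, which we estimate by (\ref{bounds}):
\begin{align*}
\ep(\lambda_\alpha^3+\lambda_\beta^3+\eta^3)|\xi_\alpha||\xi_\beta|&=O(\lambda_\alpha^{3/2}+\lambda_\beta^{3/2}+\eta^3/\ep),\\
\ep(\lambda_\alpha^2+\lambda_\beta^2+\eta^2)|\zeta_\alpha||\xi_\beta|&=O(\lambda_\alpha^{3/2}+\ep\eta^{-1/2}+\eta^{3/2}),\\
\ep|\zeta|^2&=O(\ep/\eta).
\end{align*}
All of them tend to zero, because $\eta=\sqrt\ep$.

The terms $\ep Q_1(\xi^f,\zeta^f)$ and $O(\ep^3)(|\xi|^2+|\zeta|^2)$ also tend to zero. Consequently
$$\lim Q(\xi,\zeta)=(1-|w|^2)+2Q_1\big((w,0),(\xi_\infty,\zeta_\infty)\big)+Q_2(w,0),$$
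where the forms on the right are taken at $(x_\infty,p_\infty)$ and $\eta=0$. If $w=0$, the limit is $1$. If $w\neq0$, we use
$$1-|w|^2=\lim Q_0(\xi,\zeta)\geq Q_0(\xi_\infty,\zeta_\infty),$$
and Lemma \ref{second} shows that the limit is at least $c_1|w|^2>0$. In both cases we contradict (\ref{normalize}).

By Lemma \ref{expansion}, $H_\eta\circ\Psi_\ep$ is the dual norm of a smooth positively curved Finsler metric for all small $\ep>0$. Since $V$, $\Phi_0-|p|$ and $\ep$ can be taken arbitrarily small, in this order, the metric can be taken arbitrarily $C^0$-close to the symmetric one. This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{prep}}

\subsection{The plan of the proof}

For a unit vector $p\in\fa_+$ and $x\in G$, let $\mathbf c_p(x)$ be the collection of the Fourier coefficients of the functions $t\mapsto c_{\alpha,y}(x\exp tp)$ at the frequencies in $(-\alpha(p),\alpha(p))$, for all $\alpha$ and $y$. These coefficients are $C^1$-continuous linear functionals of $X$.

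Let $L(p)\in(0,\infty]$ be the least positive number with $L(p)p\in\Lambda$. It is the period of the geodesic $\gamma_x(t)=x\exp(tp)K$. Since $M$ is irreducible, $\theta(p)$ has a positive lower bound for unit $p\in\fa_+$. We call $p$ \emph{short} if $\theta(p)L(p)\leq\pi(\dim G+2)$. There are only finitely many short directions.

\begin{lemma}\label{reduction}
Suppose that a $G$-finite vector field $X$ satisfies the following conditions.
\begin{description}
\item{\rm(a)} If $p$ is not short, then $\mathbf c_p(x)\neq0$ for all $x\in G$.
\item{\rm(b)} Let $p$ be short, let $w\in\fa$ be a unit vector orthogonal to $p$, and let $x\in G$ and $s\in\ft^*$. Then $\mathbf c_p(\exp Z\cdot x\exp(s(Z)w))\neq0$ for some $Z\in\ft$.
\end{description}
Then $X$ has the property stated in Theorem \ref{prep}.
\end{lemma}

\begin{proof}
Suppose that $V_n\to0$, that each $V_n$ generates a dense subgroup of $T$, and that admissibility of $(X,V_n)$ fails at $(x_n,p_n)$. We may assume that $(x_n,p_n)\to(x,p)$. Divide the finitely many types which occur in the functions $c_{\alpha,y}$ into classes, according to the value of $\kappa(V_n)+\mu(p_n)$. We may assume that this partition does not depend on $n$. Then $\mu(p)$ is constant on each class.

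If $|\mu(p)|<\alpha(p)$ on a class, then the sum of the components $c^{\kappa\mu}_{\alpha,y}$ over this class vanishes at $x_n$ for large $n$, and hence at $x$. In particular $\mathbf c_p(x)=0$. By (a), $p$ is short.

Consider the group generated by the differences of types in a common class. Its elements $(\kappa,\mu)$ satisfy $\mu(p)=0$ and $\kappa(V_n)+\mu(p_n)=0$. If $\mu=0$, then $\kappa=0$, by the density assumption. So this group embeds in the lattice of weights of $\exp\fa$ which vanish at $p$, and is therefore cyclic. Thus there is $s\in\ft^*$ with $\kappa+\mu(w)s=0$ for all its elements.

When $x$ is replaced by $\exp Z\cdot x\exp(s(Z)w)$, all the components in a class are multiplied by the same factor. So $\mathbf c_p$ vanishes at all these points, which contradicts (b).
\end{proof}

\medskip
We will find $X$ in a large finite dimensional $G$-invariant space $\mathcal X$ of vector fields. The $G$-finite fields are $C^1$-dense. Hence finitely many independent $C^1$-continuous functionals remain independent on $\mathcal X$, if $\mathcal X$ is large enough. We will also use the following consequence of Sard's theorem.

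\begin{description}
\item{$(*)$} Suppose that a system of linear equations on $\mathcal X$ depends smoothly on a point of a manifold $Y$, and has rank greater than $\dim Y$ at every point. Then almost every $X\in\mathcal X$ solves none of these systems.
\end{description}

Indeed, the pairs consisting of a point and a solution lie in a countable union of manifolds of dimension less than $\dim\mathcal X$. All the rank conditions below persist when $\mathcal X$ is enlarged.

Put $\Lambda^*=\{\mu\in\fa^*\mid\mu(\Lambda)\subset2\pi\Z\}$. For $h\in\Lambda$, the operator $\Ad(\exp h)$ acts on $\fp_\alpha$ as the scalar $e^{i\alpha(h)}=\pm1$. So the restriction of $c_{\alpha,y}$ to $x\exp\fa$ has its Fourier modes in $\alpha+\Lambda^*$. Conversely, every smooth function with such modes occurs, since the normal derivatives of $X$ along an embedded torus can be prescribed freely.

\subsection{The case of directions which are not short}

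We first claim that there is a finite set $\mathcal M\subset\theta+\Lambda^*$ such that, for each $p$ which is not short, the numbers $\mu(p)$, $\mu\in\mathcal M$, take more than $\dim G$ distinct values in $(-\theta(p),\theta(p))$.

The set $\{\mu(p)\mid\mu\in\theta+\Lambda^*\}$ is dense if $L(p)=\infty$, and equals $\theta(p)+\frac{2\pi}{L(p)}\Z$ otherwise. So a suitable finite set exists for each single $p$ which is not short, and it also works for all nearby directions.

Now let $p_0$ be short. By (S2), there is $\mu_0\in\theta+\Lambda^*$ with $|\mu_0(p_0)|<\theta(p_0)$. Choose a nonzero $\mu_1\in\Lambda^*$ with $\mu_1(p_0)=0$. Then the modes $\mu_0+j\mu_1$, $0\leq j\leq\dim G$, work for all $p\neq p_0$ near $p_0$. The claim follows by compactness.

Fix a unit vector $y\in\fp_\theta$. For each $\mu\in\mathcal M$ there is a complex $G$-finite field with $c_{\theta,y}(\exp h)=e^{i\mu(h)}$ for $h\in\fa$. To obtain it, approximate a smooth field with this property by a $G$-finite one, project to the mode $\mu$ by averaging over $\exp\fa$, and rescale. Let $\mathcal X$ contain the real and imaginary parts of these fields. Then the system $\mathbf c_p(x)=0$ has rank greater than $\dim G$ at $x=e$, and by invariance at every $x$.

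Only finitely many modes occur in $\mathcal X$. The system depends on $p$ only through which modes lie in the relevant intervals and which of them have equal frequencies. So there are only finitely many systems, each parametrized by $x\in G$. By $(*)$, almost every $X\in\mathcal X$ satisfies (a).

\subsection{The case of short geodesics which move}

For the rest of the proof we fix a short direction $p$, and put $L=L(p)$. The frequencies of $c_{\alpha,y}(x\exp tp)$ lie in $\alpha(p)+\frac{2\pi}L\Z$. So $\mathbf c_p(x)$ consists of
$$\iota=\sum_{\alpha\in\Delta^+}m_\alpha\max\{\alpha(Lp)/\pi-1,\,0\}$$
real functionals, and $\iota\geq1$ by (S2). These functionals are independent on the fields supported in any ball which meets $\gamma_x$. Indeed, the functions $c_{\alpha,y}$ can be prescribed freely on an arc of $\gamma_x$, and distinct exponentials are independent on an interval. We may assume that they are independent on $\mathcal X$.

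For $(x,s)\in G\times\ft^*$ and $Z\in\ft$, put $x_Z=\exp Z\cdot x\exp(s(Z)w)$. We say that $(x,s)$ is \emph{stationary} if the oriented, unparametrized closed geodesic $\gamma_{x_Z}$ does not depend on $Z$. Otherwise the family contains infinitely many distinct closed geodesics. Two of them meet in a finite set. So in that case, by the preceding paragraph, the system
\begin{equation}\label{system}
\mathbf c_p(x_Z)=0\quad\mbox{for all }Z\in\ft
\end{equation}
has infinite rank on the space of all $G$-finite fields.

On $\mathcal X$, the system (\ref{system}) is equivalent to the vanishing of all Taylor coefficients at $Z=0$. These are polynomials in $s$ and in the matrix entries of $x$. So the set of $(x,s)$ at which its rank is at most $\dim G+\dim\ft$ is a real algebraic set. This set decreases as $\mathcal X$ increases, and a decreasing chain of algebraic sets stabilizes. Therefore, for large $\mathcal X$, it consists of stationary pairs only. Applying $(*)$ to its complement, we see that almost every $X\in\mathcal X$ satisfies (b) at all pairs which are not stationary.

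\subsection{The case of stationary pairs}

\emph{Suppose first that $s=0$.} Then $T$ preserves $\gamma=\gamma_x$. The oriented closed geodesics of direction $p$ form a homogeneous space of $G$. So there are only finitely many such $\gamma$. Write $\gamma=\gamma_{x_0}$, and let $K_p$ be the stabilizer of $p$ in $K$, with Lie algebra $\fk_p$. Then $x$ and all the $x_Z$ lie in $x_0\exp(\R p)K_p$, and
\begin{equation}\label{torus}
\Ad(x_0)^{-1}\ft\subset\R p+\fk_p .
\end{equation}

Let $\mathfrak z=\{w'\in\fp\mid[p,w']=0,\ w'\perp p\}$. For $w'\in\mathfrak z$, and for $y\in\fp$ with $-\ad(p)^2y=\lambda^2y$ and $\lambda>0$, consider the function
$$\lambda\la d_yX,w'\ra+\lambda^{-1}\la d_{[w',[p,y]]}X,p\ra$$
along $x_0\exp(tp)$. Let $\mathbf c_\gamma(w')$ be the collection of its Fourier coefficients at the frequencies in $(-\lambda,\lambda)$. It is linear in $w'$. For $w'=w$ and $y\in\fp_\alpha$, the function is $\pm c_{\alpha,y}$. Thus, for $k\in K_p$, we have $\mathbf c_p(x_0k)=0$ if and only if $\mathbf c_\gamma(\Ad(k)w)=0$. Every unit vector of $\mathfrak z$ has the form $\pm\Ad(k)w$, so $\mathbf c_\gamma(w')=0$ is a nontrivial condition on $X\in\mathcal X$ for each $w'\neq0$.

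By (\ref{torus}), the subspace $\Ad(x_0)\mathfrak z$ of $\fg$ is $T$-invariant and orthogonal to $\ft$. So it is a sum of root planes of $T$, and these are pairwise inequivalent. If (\ref{system}) holds, then $\mathbf c_\gamma\circ\Ad(x_0)^{-1}$ vanishes on a nonzero $T$-orbit in this subspace. Hence it vanishes on the span of the orbit, which contains one of the root planes. This confines $X$ to a finite union of proper subspaces of $\mathcal X$.

\smallskip
\emph{Suppose now that $s\neq0$.} Then the $T$-translates of $\gamma_x$ fill up the flat $\mathcal F=x\exp(\fa)K$. So $\mathcal F$ is $T$-invariant. Let $K_\fa$ be the centralizer of $\fa$ in $K$. The stabilizer of $\exp(\fa)K$ has identity component contained in $\exp(\fa)K_\fa$, which centralizes $\fa$. Since $\ft$ is maximal abelian, it follows that $\Ad(x)\fa\subset\ft$. Thus $\mathcal F$ is a $T$-orbit.

Consequently the $T$-invariant flats are pairwise disjoint. They are finite in number, since the flats form a homogeneous space of $G$. The corresponding elements $x$ form finitely many cosets $x_j\exp(\fa)K_\fa$. The vanishing of $\mathbf c_p$ is preserved by right multiplication by $\exp(\R p)K_\fa$. So it suffices to arrange that
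\begin{equation}\label{circle}
\mathbf c_p(x_j\exp(rw))\neq0\quad\mbox{for all }j\mbox{ and all }r\in\R .
\end{equation}
If $\iota\geq2$, this holds for almost every $X\in\mathcal X$, by $(*)$ with $Y=\R$.

It remains to consider $\iota=1$. Then $m_\theta=1$ and $\theta(Lp)=2\pi$, and $\mathbf c_p(x)$ is the mean value of $c_{\theta,y}$ along $\gamma_x$. By (S4) and our assumption on $M$, the root system is of type $B_2$ or $BC_2$. In suitable coordinates $\theta=2e_1$, and the roots are $\pm2e_i$, $\pm e_1\pm e_2$, and possibly $\pm e_i$. The description of $\Lambda$ in (S2) shows that $2e_1,2e_2\in\Lambda^*$.

So on each $T$-invariant flat, the two root spaces $\fp_{2e_1}$ and $\fp_{2e_2}$ define globally parallel unit normal fields. As the flats are disjoint, there is a smooth vector field $X_0$ for which the two corresponding functions $c_{\alpha,y}$ are equal to $1$ on each of them. Since $W$ permutes the roots $\pm2e_i$, we get $\mathbf c_p(x_j\exp(rw))=\pm1$ for $X_0$, for all $j$ and $r$. This is the only place where the two exceptional spaces have to be excluded.

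Thus (\ref{circle}) holds on a $C^1$-neighborhood of $X_0$, for every short $p$ with $\iota=1$. Enlarge $\mathcal X$ so that it meets this neighborhood. All the other requirements in this section exclude only a null set of $\mathcal X$. So there is $X\in\mathcal X$ satisfying (a) and (b). By Lemma \ref{reduction}, this completes the proof of Theorem \ref{prep}.

\end{document}
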